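\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Triangulations and volume of almost hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd $n\geq 5$ we construct closed $n$-manifolds, with sectional
curvature arbitrarily close to $-1$ and volume $v\to\infty$, which cannot be
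triangulated with fewer than $c\,v^{(n-1)/(n-3)}$ simplices. Thus, even under
almost constant curvature, the linear control of the homology by the volume
does not extend to triangulations. The obstruction is an eta invariant carried
by a twisted Margulis tube. We close up the tube by a hyperbolization procedure
whose cost in volume is linear.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statements of the main results}

How many simplices are needed to build a negatively curved manifold of given
volume? In dimension $3$ there is no bound, because of Dehn filling. In higher
dimensions there are finiteness theorems, going back to Wang and to Gromov
\cite{Gr}, and the known estimates suggest a linear bound.

Gromov bounded the Betti numbers linearly by the volume (see \cite{BaGS}).
Gelander \cite{Gel} conjectured that an irreducible locally symmetric manifold
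$M$ of dimension at least $4$ has the homotopy type of a simplicial complex of
bounded degree with $O(\vol M)$ vertices. He proved this for non-compact
arithmetic manifolds, and Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} proved
it for all arithmetic ones. For curvature $-1\leq K<0$ and dimension at least
$4$, Bader, Gelander and Sauer \cite{BGS} obtained linear models for the pair
formed by $M$ and its thin part. They deduced that the logarithm of the torsion
in homology is $O(\vol M)$.

These results concern the homotopy type. When the injectivity radius is bounded
from below, $M$ itself has a triangulation of linear size. One might expect the
same in general, since each thin component of a closed negatively curved
manifold is just a disc bundle over a circle. We shall show that this
expectation is wrong.

\begin{defn}
A Riemannian manifold is {\bf $\epsilon$-pinched} if its sectional curvatures
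lie in $[-1-\epsilon,-1+\epsilon]$. For a closed smooth $n$-manifold $M$, let
$\Delta(M)$ be the least number of $n$-simplices in a PL triangulation
compatible with its smooth structure. The degrees of the vertices are not
restricted.
\end{defn}

\begin{thm}\label{main}
Let $n\geq5$ be odd and let $\epsilon>0$. There are $c>0$ and closed connected
oriented $\epsilon$-pinched $n$-manifolds $M$ of arbitrarily large volume with
$$
 \Delta(M)\geq c\cdot\vol(M)^{\frac{n-1}{n-3}}.
$$
\end{thm}

In particular, every metric on such an $M$ with $|K|\leq1$ and injectivity
radius at least $1$ has volume at least $c'\vol(M)^{(n-1)/(n-3)}$.

\begin{rem}
We do not obtain curvature exactly $-1$, and the corresponding question for
hyperbolic manifolds is not settled here. Neither is the non-arithmetic case of
Gelander's conjecture. Our examples are, however, exactly hyperbolic on their
thin parts, which is where the obstruction is located.
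\end{rem}

\subsection{Hypersurfaces with large homology}

Theorem \ref{main} is a consequence of the following statement, which does not
mention triangulations.

\begin{thm}\label{hyp}
Let $n=2m+1\geq5$ and $\epsilon>0$. There are $c,C>0$ such that for every large
integer $R$ there are a closed connected oriented $\epsilon$-pinched
$n$-manifold $M$, a flat unitary line bundle $L$ on $M$ and a class
$\sigma\in H^1(M;\BZ/2)$ with the following properties.
\begin{enumerate}
\item $cR^{m-1}\leq\vol(M)\leq CR^{m-1}$.
\item Every closed, locally flat PL hypersurface $F\subset M$ dual to $\sigma$
satisfies $\dim H_m(F;L)\geq cR^m$.
\end{enumerate}
If $m$ is odd, then $L$ is trivial.
\end{thm}

Formally putting $m=1$ gives bounded volume and unbounded genus. So Theorem
\ref{hyp} can be viewed as what remains of Dehn filling in higher dimensions.

\subsection{Hyperbolization with linear volume}

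The tool used to close up our tubes also gives a form of Ontaneda's Riemannian
hyperbolization theorem \cite{On} with a volume estimate.

\begin{thm}\label{dom}
For every $n\geq2$ and $\epsilon>0$ there is $C$ with the following property.
Every closed connected oriented Riemannian $n$-manifold $W$ with $|K|\leq1$ and
injectivity radius at least $1$ receives a map of degree one from a closed
$\epsilon$-pinched manifold of volume at most $C\cdot\vol(W)$.
\end{thm}

Here is an outline of the argument. Take a loxodromic isometry $\gamma$ of
$\BH^{2m+1}$ with translation length $R^{-m-1}$ and with $m$ generic rotation
angles $\theta_j$ of size $1/R$. Its Margulis tube has volume about $R^{m-1}$.
Its contribution to the eta invariant is about
$\prod_j\cot(\theta_j/2)\asymp R^m$. We build a closed manifold of volume
$O(R^{m-1})$ out of two copies of this tube, one copy of its double cover, and a
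thick remainder. A suitable difference of twisted eta invariants sees only the
odd powers of $\gamma$, so it has size $R^m$. On the other hand, this difference
is bounded by the homology of any hypersurface in a certain mod $2$ class.

Linear bounds for differences of eta invariants in bounded geometry are due to
Cheeger and Gromov \cite{CG}. Cha \cite{Cha} and Lim and Weinberger \cite{LW}
used such invariants to bound the size of triangulations from below, for
example for lens spaces. The inequality in section \ref{s3} is a twisted form of
an argument of Hirzebruch and J\"anich \cite{HJ}. The contribution of a closed
geodesic to the eta invariant was computed by Millson \cite{Mil}.

Our hyperbolization uses the pieces of Charney and Davis \cite{CD}. The idea of
correcting angles slowly across very wide collars comes from Gromov and Thurston
\cite{GT} and from Ontaneda \cite{On}. We need constants which are uniform in
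the presence of cone points with arbitrarily large links, and therefore give a
complete construction, in sections \ref{s5} and \ref{s6}.

\section{Notations, definitions and background}\label{s2}

The letters $c,C$ denote positive constants which may depend on $n$ and
$\epsilon$, but never on $R$.

A family of compact Riemannian manifolds has {\bf bounded geometry} if the
boundaries have product collars of a fixed width and, on the doubles, the
injectivity radius is uniformly bounded from below and each covariant derivative
of the curvature is uniformly bounded. We use two standard facts about such a
family.

\begin{enumerate}
\item[(F1)] Its members have smooth triangulations, with the boundary as a
subcomplex, whose simplices have uniformly $C^2$-bounded and uniformly
non-degenerate parametrizations (cf.\ \cite{CMS}, \cite{Bow}). The number of
simplices is then $O(\vol)$.
\item[(F2)] In a closed member, every class in $H^1(\,\cdot\,;\BZ/2)$ is dual to
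a smooth hypersurface with a tubular neighborhood of uniform width and with
uniform bounds on the second fundamental form and its derivatives.
\end{enumerate}

For (F2), cover the manifold by boundedly many families of far apart balls.
Perturb a section of the corresponding flat real line bundle on one family at a
time, each perturbation being much smaller than the transversality already
achieved. Sard's theorem and compactness give uniform transversality to zero at
each step.

A point $x$ of a length space is {\bf $\delta$-hyperbolic} if the ball $B(x,10)$
is homeomorphic to an open subset of $\BH^n$ by a map which changes lengths by a
factor of at most $1+\delta$. The next lemma allows us to ignore derivatives of
metrics. It is a version of the smoothing argument of Shikata \cite{Sh} and
Karcher \cite{Ka}.

\begin{lem}[{\bf Smoothing}]\label{smooth}
Given $n$ and $\epsilon$, the following holds for all small $\delta$. Let $Z$ be
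a compact length space and $A\subset Z$ a closed set. Assume that $Z\setminus A$
is a (possibly empty) hyperbolic $n$-manifold, and that all points within
distance $10$ of $A$ are $\delta$-hyperbolic. Then $Z$ has a smooth structure
and an $\epsilon$-pinched metric which is $2$-bi-Lipschitz to the given one and
agrees with it outside the $5$-neighborhood of $A$. The first $10n$ covariant
derivatives of its curvature are bounded by $1$.
\end{lem}

\begin{proof}
Here $o(1)$ refers to $\delta\to0$. Split a maximal $1$-separated subset of $A$
into $b=b(n)$ classes, each of them $20$-separated. We treat the classes in
turn. At each stage we have an open set $U$, initially $Z\setminus A$, with a
smooth metric. This metric is locally $(1+o(1))$-bi-Lipschitz to the given one,
and locally $o(1)$-close to a hyperbolic metric with as many derivatives as we
prescribed.

Let $p$ belong to the next class, and let $f:B(p,10)\to\BH^n$ be its chart.
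Mollify $f$ over $U$, at a scale which is a small constant at distance at least
$1/(10b)$ from $Z\setminus U$, and is comparable to a small multiple of the
distance to $Z\setminus U$ elsewhere. On each ball of the mollifying radius $s$,
the map $f$ is within $o(1)\cdot s$ of an isometry of the nearby hyperbolic
metric. So the mollified map $f'$ is still $(1+o(1))$-bi-Lipschitz. Where the
scale is constant, $f'$ is smooth and pulls the metric of $\BH^n$ back to a
metric which is $o(1)$-close to that of $U$, with derivatives.

Use $f'$ as a smooth chart on $B(p,3)$, and patch the two metrics by a partition
of unity. The new set $U$ contains the old one and the balls $B(p,3)$, each
shrunk by $1/(2b)$. Every unit ball of $Z$ lies in $Z\setminus A$ or in some
$B(p,3)$. Hence $U=Z$ after $b$ steps.
\end{proof}

Now let $n=2m+1$. For a flat unitary line bundle $L$ on a closed oriented
Riemannian $n$-manifold, let $D_L$ be the odd signature operator on $L$-valued
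forms of even degree. Its {\bf eta invariant} \cite{APS} is
$$
 \eta(L)=\frac2{\sqrt\pi}\int_0^\infty\Tr\big(D_Le^{-t^2D_L^2}\big)\,dt .
$$

Let $\gamma$ be an isometry of $\BH^n$ which translates a geodesic by $\ell>0$
and rotates the normal space $\BC^m$ by the angles $\theta_1,\dots,\theta_m$.
Let $a$ be an odd function on $\BR$ whose Fourier transform $\hat a$ is smooth
and compactly supported, and let $K_a$ be the kernel of $a(D)$ on $\BH^n$. We
use the hyperbolic term of the odd Selberg trace formula (\cite{Mil}; see also
\cite{MS}, \cite{BO}). For $k\neq0$,
\begin{equation}\label{orb}
 \int_{\langle\gamma\rangle\backslash\BH^n}
 \operatorname{tr}\big(K_a(x,\gamma^kx)\gamma^k\big)\,dx
 =c_n\,\ell\,\hat a(k\ell)\prod_{j=1}^m
 \frac{\sin k\theta_j}{\cosh k\ell-\cos k\theta_j},
\end{equation}
where $c_n\neq0$ depends only on $n$ and the orientation.

\section{Bounding eta invariants by hypersurfaces}\label{s3}

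We identify a class in $H^1(M;\BZ/2)$ with a flat line bundle with holonomy
$\pm1$.

The following construction will be used twice. Let $F$ be a hypersurface dual to
$\sigma$ in a closed oriented manifold $M$. Cut $M\times[-1,1]$ open along
$F\times[0,1]$, take two copies, and glue them crosswise along the cut. The
result $P(M,F)$ is an oriented double cover of $M\times[-1,1]$, branched along
$F\times\{0\}$. Over $M\times\{-1\}$ it consists of two copies of $M$. Over
$M\times\{1\}$ it is the double cover defined by $\sigma$.

\begin{lem}\label{BL}
Let $M$ be a closed oriented Riemannian manifold of dimension $2m+1$, let $L$ be
a flat unitary line bundle, and let $F$ be a closed, locally flat PL
hypersurface dual to $\sigma\in H^1(M;\BZ/2)$. Then
$$
 |\eta(L)-\eta(L\otimes\sigma)|\leq\dim H_m(F;L).
$$
\end{lem}

\begin{proof}
Let $\iota$ be the deck involution of $P=P(M,F)$. Let $\sign(\iota,P;L)$ be its
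equivariant signature for the intersection form on $H_{m+1}(P;L)$. This number
does not depend on $F$. Indeed, two choices of $F$ are cobordant in
$M\times[0,1]$. So the two manifolds $P$, glued along their boundaries, bound
equivariantly over $M$, and Novikov additivity applies.

To compute it, take $F$ smooth. The normal bundle of the fixed set of $\iota$
has finite structure group, so we may choose an invariant metric, a product near
$\partial P$, for which this bundle is flat. The fixed point term in the
equivariant signature theorem for manifolds with boundary (\cite{APS},
\cite{Do}) is a multiple of the Euler form of the normal bundle, and hence
vanishes. The two copies of $M$ are exchanged by $\iota$ and contribute nothing.
Therefore
$$
 \sign(\iota,P;L)=\pm\big(\eta(L)-\eta(L\otimes\sigma)\big).
$$

Return to the given $F$. Each of the two halves of $P$ deformation retracts to a
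copy of $M$ in $\partial P$. Their intersection deformation retracts to $F$. By
the Mayer--Vietoris sequence, the image of $H_{m+1}(\partial P;L)$ has
codimension at most $\dim H_m(F;L)$ in $H_{m+1}(P;L)$. This bounds the rank of
the intersection form, and hence the signature.
\end{proof}

\begin{proof}[Theorem \ref{hyp} implies Theorem \ref{main}]
Given a triangulation of $M$, choose a section of the real line bundle $\sigma$
which has unit length at the vertices and is affine on simplices. Its zero set
$F$ is a locally flat PL hypersurface dual to $\sigma$. It is a cell complex
with at most one $m$-cell in each $(m+1)$-simplex. So
$cR^m\leq2^{n+1}\Delta(M)$. Finally, $\frac m{m-1}=\frac{n-1}{n-3}$.
\end{proof}

\section{A twisted tube of small volume}\label{s4}

Fix $m\geq2$. Let $R$ be a large integer and put $\ell=R^{-m-1}$. For
$\theta\in[1/R,2/R]^m$ and $k\neq0$ write
$$
 b_{kj}=\cosh k\ell-\cos k\theta_j,\qquad
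 w_k=\frac{\ell}{\prod_jb_{kj}},\qquad
 \tau_k=\frac1k\prod_j\frac{\sin k\theta_j}{b_{kj}} .
$$
The numbers $w_k$ will measure volume, and the numbers $\tau_k$ will be the
contributions to the eta invariant.

\begin{lem}\label{angles}
For all large $R$ there is $\theta\in[1/R,2/R]^m$ such that
$$
 \sum_{k=1}^{1/\ell}w_k\leq CR^{m-1}
 \qquad\text{and}\qquad
 \tau_1-\sum_{k=3}^{1/\ell}|\tau_k|\geq\tfrac12R^m .
$$
\end{lem}

\begin{proof}
For $k\leq R$ we have $b_{kj}\geq ck^2/R^2$. Hence
$\sum_{k\leq R}w_k\leq C\ell R^{2m}=CR^{m-1}$.

Choose $\theta$ uniformly at random. For $k>R$, the angles $k\theta_j$ are
independent and have bounded densities modulo $2\pi$. Since
$\cosh k\ell-\cos x\geq c(k^2\ell^2+x^2)$ for $|x|\leq\pi$, we get
$$
 \mathbb E\,w_k^p\leq C_p\,\ell^p(k\ell)^{m(1-2p)}\qquad(p>1/2).
$$
Taking $p=1$ gives
$$
 \mathbb E\sum_{k>R^m}w_k\leq C(\ell R^m)^{1-m}=CR^{m-1}.
$$
Taking $p=\frac{2m+1}{4m}<1$ gives
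$$
 \mathbb E\Big(\sum_{R<k\leq R^m}w_k\Big)^p
 \leq C\ell^{p-1/2}\sum_{k\leq R^m}k^{-1/2}\leq CR^{p(m-1)}.
$$
By Markov's inequality some $\theta$ satisfies the first assertion. Fix it.

Put $\Theta=\prod_j(2/\theta_j)\geq R^m$. Then $\tau_1=(1+o(1))\Theta$ as
$R\to\infty$. For $k\leq R$,
$$
 |\tau_k|\leq k^{-1}\prod_j\cot(k\theta_j/2)\leq k^{-m-1}\Theta,
$$
and $\sum_{k\geq3}k^{-3}<1/10$. For the remaining $k$ we use
$\sin^2k\theta_j\leq2b_{kj}$ and the Cauchy--Schwarz inequality:
$$
 \sum_{R<k\leq1/\ell}|\tau_k|
 \leq C\ell^{-1/2}\sum_{R<k\leq1/\ell}\frac{\sqrt{w_k}}k
 \leq CR^{\frac{m+1}2}R^{\frac{m-1}2}R^{-\frac12}=CR^{m-\frac12}.
$$
The second assertion follows.
\end{proof}

Let $\gamma$ be the isometry of $\BH^{2m+1}$ with these parameters. Use
coordinates $(u,y)\in\BR\times\BC^m$, where $u$ is the position along the axis,
$y=\xi\sinh r$ with $\xi\in S^{2m-1}$, and $r$ is the distance to the axis. The
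metric is $dr^2+\cosh^2r\,du^2+\sinh^2r\,d\xi^2$, the volume form is $du\,dy$,
and
\begin{equation}\label{disp}
 \cosh d(x,\gamma^kx)=\cosh k\ell+\sum_jb_{kj}|y_j|^2 .
\end{equation}
Thus the set where $\gamma^k$ has displacement at most $1$ is empty for
$|k|>1/\ell$. Otherwise it has volume at most $Cw_k$ in
$\langle\gamma\rangle\backslash\BH^n$. Consequently
\begin{equation}\label{count}
 \int_{\langle\gamma\rangle\backslash\BH^n}
 \#\{k\neq0:d(x,\gamma^kx)\leq1\}\,dx\leq CR^{m-1}.
\end{equation}

The thin part is far from round, so we cut it off at a variable radius. Let
$E=\langle\gamma\rangle\backslash(\BR\times S^{2m-1})$, with the metric
$g_E=du^2+d\xi^2$. Let $s(x)\leq3/R$ be the length of the shortest
non-contractible loop at $x\in E$. Then $s$ is $2$-Lipschitz, and
\begin{equation}\label{s}
 s^2\asymp\min_{1\leq k\leq1/\ell}\ \sum_jb_{kj}|\xi_j|^2 .
\end{equation}
Whitney regularization gives a smooth function $\tilde s\asymp s$ with
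$|\nabla^i\tilde s|\leq C_is^{1-i}$. For a small $\delta>0$, to be fixed in terms
of $n$ and $\epsilon$, define a metric $h$ on $E$ and a function $t$ off the axis
by
$$
 h=(\delta\tilde s)^{-2}g_E,\qquad e^t=\tfrac12\delta\tilde s\,e^r .
$$

\begin{lem}\label{tube}
Fix a small $\delta$ and a number $t_1\geq0$.
\begin{enumerate}
\item As $R$ varies, the manifolds $(E,h)$ have bounded geometry and volume
$\asymp R^{m-1}$.
\item The tube $T=\{t\leq t_1\}\subset\langle\gamma\rangle\backslash\BH^n$,
including its core, has volume $\asymp R^{m-1}$.
\item On $\{t\geq0\}$, the hyperbolic metric is $(1+O(\delta))$-bi-Lipschitz to
$dt^2+e^{2t}h$, and every non-trivial power of $\gamma$ has displacement greater
than $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Bounded geometry follows from the estimates on $\tilde s$, since the injectivity
radius of $g_E$ is $s/2$. The identity
$$
 \int_{S^{2m-1}}\Big(\sum_jb_j|\xi_j|^2\Big)^{-m}d\xi
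 =\frac{\vol(S^{2m-1})}{\prod_jb_j}
$$
and \eqref{s} give $\int_Es^{-2m}\leq C\sum_kw_k\leq CR^{m-1}$. The opposite
bound follows from $s\leq3/R$. This proves (1), and integrating in $r$ proves
(2).

For (3), note that $e^{2t}h=\frac14e^{2r}g_E$ and $dr=dt-d\log\tilde s$, and that
$d\log\tilde s$ has $h$-norm $O(\delta)$. On $\{t\geq0\}$ we also have
$e^{-r}=O(\delta s)$. This gives the comparison of metrics and, by \eqref{disp}
and \eqref{s}, the bound on displacements.
\end{proof}

\section{Changing the angles of an orthant}\label{s5}

We need maps from a right-angled corner to a corner with arbitrary angles. They
should be compatible with passing to a face, and with forgetting walls which are
orthogonal to the others and much farther away. Write $\BR_+=[0,\infty)$, and
let $B_J$ denote the principal submatrix of $B$ with index set $J$.

\begin{lem}\label{orthant}
To every positive definite matrix $B$, indexed by a finite set $I$, one can
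assign a homeomorphism $\Psi_B$ of $\BR_+^I$ which is homogeneous of degree one,
preserves each face and is natural under relabelling of $I$, so that the
following hold.
\begin{enumerate}
\item $B(\Psi_By,\Psi_By)=|y|^2$.
\item The restriction of $\Psi_B$ to the face $\BR_+^J$ is $\Psi_{B_J}$.
\item Suppose that $I=J\sqcup J'$ and $B=B_J\oplus\Id$. If $y_k\geq\Lambda y_j$
for all $j\in J$, $k\in J'$, then $\Psi_B(y)=(\Psi_{B_J}(y_J),y_{J'})$.
\item On the open orthant, $\Psi_B$ is smooth, $D\Psi_B$ and its inverse are
bounded by $\Lambda$, and $B\mapsto D\Psi_B$ is continuous for the supremum norm.
\end{enumerate}
The constant $\Lambda$ is uniform for $B$ in a compact set.
\end{lem}

\begin{proof}
For $s\in[0,1]$ and $\emptyset\neq S\subset I$, let $q_S(z)$ be the quadratic
form $(1-s)\Id+sB_S$ evaluated at $z_S$. Let $e_S=\sum_{i\in S}z_i\partial_i$.
Fix a smooth function $\psi$ which is $0$ on $(0,2]$ and $1$ on $[4,\infty)$. For
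$S\subset T$ put
$$
 \psi_{S,T}(z)=\prod_{i\in S,\ j\in T\setminus S}\psi(z_j/z_i).
$$
By induction on $|T|$, define functions $\mu_T(s,z_T)$ and vector fields $V_T$ on
the open orthant by
$$
 V_T=\sum_{\emptyset\neq S\subset T}\psi_{S,T}\,\mu_S\,e_S,
 \qquad(\partial_s+V_T)q_T=0 .
$$
Since $\psi_{T,T}=1$ and $e_Tq_T=2q_T$, this means that
\begin{equation}\label{mu}
 \mu_T=-\frac{\partial_sq_T}{2q_T}
 -\sum_{\emptyset\neq S\subsetneq T}\psi_{S,T}\,\mu_S\,\frac{e_Sq_T}{2q_T}.
\end{equation}
Let $\Psi_B$ be the flow of $V_I$ from time $0$ to time $1$. Then (1) holds.

Let $\mathcal A$ be the algebra of smooth functions which are bounded together
with all their derivatives in the variables $\log z_i$, $s$ and $B$, for $B$ in a
compact set. We claim that
$$
 \mu_T\in\mathcal A,\qquad
 z_j\partial_j\mu_T\in\frac{z_j}{|z_T|}\mathcal A .
$$
On the support of $\partial_j\psi_{S,T}$ we have $z_j\asymp|z_S|$. So, by
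induction, $z_j\partial_j(\psi_{S,T}\mu_S)\in\frac{z_j}{|z_S|}\mathcal A$.
Moreover $e_Sq_T/q_T\in\frac{|z_S|}{|z_T|}\mathcal A$, and applying
$z_j\partial_j$ to either of the quotients in \eqref{mu} gives an element of
$\frac{z_j}{|z_T|}\mathcal A$. The claim now follows from \eqref{mu}.

Thus $V_I$ has coefficients in $\mathcal A$ when written in the coordinates
$\log z_i$, and its ordinary Jacobian matrix has entries in $\mathcal A$. By the
first property, trajectories move a bounded distance in logarithmic coordinates,
and depend there on $B$ in a uniformly Lipschitz way. The second property and
the variational equation then give (4). In particular $V_I$ and $\Psi_B$ extend
to the closed orthant as Lipschitz maps.

Let $z_j\to0$ with the other coordinates fixed. The terms of $V_T$ with
$j\in T\setminus S$ vanish, and the term with $S=\{j\}$ tends to zero. By
induction, the remaining terms tend to the corresponding terms of
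$V_{T\setminus\{j\}}$. This gives (2).

For (3), we may assume $J\neq\emptyset$. Suppose that $z_k\geq4z_j$ for all
$j\in J$, $k\in J'$, and let $T\supsetneq J$. Then $\psi_{S,T}=\psi_{S,J}$ for
$S\subset J$, and $\psi_{S,T}=0$ unless $S\subset J$ or $S\supset J$. By
induction on $|T|$ we get $V_T=V_J+\mu_Te_T$. Since
$q_T=q_J+|z_{T\setminus J}|^2$, it follows that $\mu_T=0$. So $V_I=V_J$ in this
region. For $\Lambda$ large, the trajectory of $y$ stays in it.
\end{proof}

Write $\BH^n$ as the hyperboloid $\langle u,u\rangle+|y|^2=-1$ in
$\BR^{n-|I|,1}\times\BR^I$, with metric $g_0$. On the corner $\{y\geq0\}$ define
\begin{equation}\label{gB}
 g_B=g_0-|dy|^2+B(d\Psi_B,d\Psi_B).
\end{equation}
By (1), the map $(u,y)\mapsto(u,\Psi_By)$ is an isometry from $g_B$ to the corner
$\{z\geq0\}$ of the hyperboloid $\langle u,u\rangle+B(z,z)=-1$. In polar
coordinates around $\{y=0\}$, this map changes only the spherical factor of the
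metric. Hence, for $B$ in a compact set:
\begin{equation}\label{unif}
\begin{gathered}
 g_B\text{ is uniformly bi-Lipschitz to }g_0,\\
 g_{B'}/g_B\to1\text{ uniformly on the corner as }|B'-B|\to0 .
\end{gathered}
\end{equation}

\section{Hyperbolizing a complex with cone points}\label{s6}

Let $\mathcal T$ be a cone glued from Euclidean polyhedral cones. Its
{\bf hyperbolic cone} $H(\mathcal T)$ is the hyperboloid $-u_0^2+|z|^2=-1$,
$u_0>0$, in $\BR\times\mathcal T$. The metric is $d\rho^2+\sinh^2\rho\,g$, where
$g$ is the metric of the link.

A piecewise Euclidean complex $W$ is {\bf $\delta$-flat} at $w$ if the tangent
cone $T_wW$ has a homeomorphism to $\BR^n$ which is linear and
$(1+\delta)$-bi-Lipschitz on the cone of each simplex. Normalizing this map
radially shows that $H(T_wW)$ is then $(1+O(\delta))$-bi-Lipschitz to $\BH^n$.

\begin{prop}\label{hyperbolize}
Let $\delta>0$ be small, and let $\mathcal S$ be a compact family of
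non-degenerate Euclidean $n$-simplices. There is $\rho_0$, and for every $\rho_1$
there is $C$, with the following property.

Let $W$ be a closed oriented simplicial pseudomanifold made of $N$ simplices from
$\mathcal S$, which is $\delta$-flat outside a set $\mathcal V$ of vertices. Then
there are a closed oriented pseudomanifold $Z$ with a length metric and a map
$\pi:Z\to W$ such that:
\begin{enumerate}
\item $\vol(Z)\leq CN$.
\item Each vertex $a$ of $W$ has a single preimage, near which $\pi$ is an
orientation preserving homeomorphism. The $\rho_1$-ball around this preimage is
isometric, cell by cell, to the $\rho_1$-ball around the tip of $H(T_aW)$.
\item Every point at distance at least $\rho_0$ from $\pi^{-1}(\mathcal V)$ is
$O(\delta)$-hyperbolic, where the implied constant depends only on $n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r$ be a large number, depending only on $\delta$, $\mathcal S$ and $\rho_1$.

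\medskip

{\bf The piece.} We recall the construction of \cite{CD}. Let
$\mathcal O=\BZ[\sqrt2]$ and $f=-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. Let $\Gamma$ be
the principal congruence subgroup of level $q$ in $\SO(f,\mathcal O)$, where the
integer $q$ is large and sufficiently divisible. The spinor norm takes finitely
many values on $\SO(f,\mathcal O)$, and on $\Gamma$ it is a square at every odd
prime dividing $q$. So we may assume that it is trivial on $\Gamma$, and then
$\Gamma$ preserves each sheet of the hyperboloid. The manifold
$\Gamma\backslash\BH^n$ is closed and oriented, and we may assume that its
injectivity radius exceeds $10r$.

Let $e_0,\dots,e_n$ be the standard basis. If $v\in\Gamma e_i$ and
$v'\in\Gamma e_j$ with $i,j\geq1$, then $\langle v,v'\rangle-\delta_{ij}$ lies in
$q\mathcal O$, and its Galois conjugate has absolute value at most $2$. So it is
zero or has absolute value at least $q^2/2$. If it is zero and $i=j$, then
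$v=v'$, since the conjugate form is definite. Hence the images $Y_i$ of the
hyperplanes $e_i^\perp$ are embedded cooriented hypersurfaces. For $q$ large,
each $Y_i$ appears in a ball of radius $10r$ as at most one hyperplane, and these
hyperplanes are mutually orthogonal.

The permutations of $e_1,\dots,e_n$ act on $\Gamma\backslash\BH^n$. We need two
further facts.
\begin{itemize}
\item The transposition $(ij)$ fixes $Y_i\cap Y_j$ pointwise and exchanges the
two normals. Indeed, if $v\in\Gamma e_i$ and $v'\in\Gamma e_j$ are orthogonal,
the reflection in $v-v'$ is integral and congruent to $(ij)$ modulo $q$.
\item $\bigcap_iY_i$ is a single point. Indeed, let $v_i\in\Gamma e_i$ be
mutually orthogonal, and let $g\in\SO(f)$ send each $e_i$ to $v_i$. The entries
of $ge_0$ are minors of $(v_1,\dots,v_n)$ multiplied by $\pm1$ or $\pm\sqrt2$.
So $g$ is integral and $g\equiv1$ modulo $q$, that is, $g\in\Gamma$.
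\end{itemize}

Let $X$ be $\Gamma\backslash\BH^n$ cut open along the $Y_i$, and let $d_i$ be the
distance to $Y_i$. Label the two sides of $Y_i$ by $0$ and $1$. In this way the
faces of $X$ correspond to those of the cube $[0,1]^n$, with one vertex of $X$
for each vertex of the cube.

\medskip

{\bf The space.} Divide each simplex of $W$ into $n+1$ convex cubes, according to
which barycentric coordinate is largest. The ratios of the other barycentric
coordinates to the largest one identify such a cube with $[0,1]^n$. Adjacent
cubes are glued by permutations of the coordinates. Replace each cube by a copy
of $X$, and glue the copies by the same permutations. This defines $Z$. By the
first fact above, the copies of $X$ are arranged around each face exactly as the
cubes are.

Define $\pi$ on each copy of $X$ by letting its $i$-th coordinate be
$\min(d_i,1)/2$ on the side $0$ and $1-\min(d_i,1)/2$ on the side $1$. The
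topological part of (2) follows from the second fact.

\medskip

{\bf The metric.} On a cube $Q$, with coordinates $t=(t_1,\dots,t_n)$, let $G(t)$
be the Gram matrix of the covectors $dt_i$ in the Euclidean metric of $W$. Put
$\chi=\operatorname{diag}(1-2t_i)$ and
$$
 B(t)=\big(\chi G\chi+\Id-\chi^2\big)^{-1}.
$$
These matrices range over a compact set of positive definite matrices, and are
uniformly Lipschitz in $t$. They have the following properties.
\begin{enumerate}
\item[(a)] If $t_i=1/2$, the $i$-th row of $B$ is that of the identity.
\item[(b)] If $t_i\in\{0,1\}$, then deleting the $i$-th row and column of $B$
gives the matrix defined by the same formula on that facet. To see this, recall
that deleting them from a matrix amounts to taking a Schur complement in its
inverse. Since $\chi_i^2=1$, the Schur complement commutes with the operation
$G\mapsto\chi G\chi+\Id-\chi^2$.
\item[(c)] If $t_i\in\{0,1\}$ for all $i\in J$, then $(B^{-1})_J$ is the Gram
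matrix of the inward conormals $\pm dt_i$, $i\in J$.
\end{enumerate}

Define a second map $\pi_r:X\to[0,1]^n$. Its $i$-th coordinate is the label of
the side when $d_i\leq r$, is $1/2$ when $d_i\geq2r$, and is affine in $d_i$ in
between. This map is $O(1/r)$-Lipschitz.

For $x\in X$, let $I(x)=\{i:d_i(x)<3r\}$. Near $x$, the functions
$y_i=\sinh d_i$, $i\in I(x)$, are the coordinates of a corner as in section
\ref{s5}. On the copy of $X$ corresponding to $Q$, let the tensor $g$ at $x$ be
the value at $x$ of \eqref{gB} for the \emph{constant} matrix
$B(\pi_r(x))_{I(x)}$.

The value does not change if we add or remove indices with $2.9r<d_i(x)<4r$.
Indeed, for $r$ large, the interval $[\sinh2r,\sinh2.9r]$ contains a subinterval
of ratio $2\Lambda$ which is free of the numbers $y_i(x)$. By (a) and Lemma
\ref{orthant}(3), the coordinates above this gap play no role. By (b) and Lemma
\ref{orthant}(2), the tensors agree on common faces. So $g$ defines a length
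metric on $Z$, and by \eqref{unif} it is bi-Lipschitz to $g_0$ with a constant
independent of $r$. This gives (1).

On the $r$-ball around the preimage of a vertex $a$, the map $\pi_r$ is constant,
and $B=G^{-1}$ is the metric of the corresponding cell of $T_aW$. This gives the
rest of (2).

\medskip

{\bf The local model.} Fix $x\in Z$, in the piece corresponding to a cube $Q$.
Put $I=I(x)$ and $J=\{i:d_i(x)\leq r/2\}$. Let $Q_J$ be the face of $Q$ determined
by the sides of the walls in $J$ on which $x$ lies. It contains $\pi_r(x)$. For
$r$ large, the $g$-ball of radius $20$ around $x$ meets only walls from $J$. So it
lies in the pieces corresponding to the cubes which contain $Q_J$.

On each of these pieces, replace $B$ by its value at $\pi_r(x)$, and use the
index set $I$ throughout the ball. By \eqref{unif}, this changes lengths by a
factor of at most $1+\delta$ if $r$ is large.

The new metric is that of a subset of the hyperboloid in
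$\BR^{n-|I|,1}\times\mathcal C$, where $\mathcal C$ is glued from the Euclidean
cones $(\BR^{I\setminus J}\times\BR_+^J,B_I)$, one for each cube. Their common
subspace $\BR^{I\setminus J}$ splits off orthogonally. By (c), the other factor
is the normal cone of $Q_J$ in $W$. Thus the hyperboloid is $H(T_wW)$, where $w$
is a point in the relative interior of $Q_J$. If $w\notin\mathcal V$, it follows
that $x$ is $O(\delta)$-hyperbolic.

Finally, suppose that $w\in\mathcal V$. The cover of the link of $w$ by open stars
of vertices has a Lebesgue number bounded from below in terms of $\mathcal S$. So
a ball of radius $20$ which is sufficiently far from the tip of $H(T_wW)$ lies in
the cone over one such star. This cone is an open subset of $H(T_{w'}W)$, where
$w'$ is an interior point of an edge at $w$. As $W$ is $\delta$-flat at $w'$, this
proves (3).
\end{proof}

\begin{rem}\label{flat}
Suitable complexes $W$ come from (F1). Subdivide the simplices edgewise until
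the mesh is a small number $\lambda$, and replace each one by the Euclidean
simplex with the same edge lengths. The new metric is
$(1+O(\lambda))$-bi-Lipschitz to the old one on every simplex. For fixed
$\lambda$, the shapes lie in a compact family and the number of simplices is
$O(\vol)$.

If there is a boundary, cone off each boundary component, using Euclidean
simplices whose new edges have length $1$. Such a cone is
$(1+O(\lambda))$-bi-Lipschitz to the cone $d\rho^2+\rho^2h$, $\rho\leq1$, where
$h$ is the metric of the component. For small $\lambda$, the resulting complex is
therefore $\delta$-flat except at the cone points, and the links of these points
are $(1+\delta)$-bi-Lipschitz to the boundary components.
\end{rem}

\begin{proof}[Proof of Theorem \ref{dom}]
After the usual smoothing of the metrics, the manifolds in question form a family
of bounded geometry. Apply Remark \ref{flat}, Proposition \ref{hyperbolize} with
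$\mathcal V=\emptyset$, and Lemma \ref{smooth} with $A=Z$. By
\ref{hyperbolize}(2), the map $\pi$ has degree one on the component containing
the preimage of a vertex.
\end{proof}

\section{The proof of Theorem \ref{hyp}}\label{s7}

\subsection{Constructing the manifold}

Choose $\delta$ small in terms of $n$ and $\epsilon$, and let $(E,h)$ be as in
section \ref{s4}. Let $\phi\in H^1(E;\BZ)$ be the class with $\phi(\gamma)=1$.
Choose a hypersurface $F_0\subset E$ dual to $\phi$ modulo $2$, as in (F2), and
form the branched cover $P=P(E,F_0)$ of section \ref{s3}.

Pull back the product metric of $E\times[-1,1]$, and smooth the cone angle $4\pi$
in the uniform tubular neighborhood of the branch locus. The manifolds $P$ then
have bounded geometry and volume $O(R^{m-1})$. The boundary of $P$ consists of
two copies of $(E,h)$, \emph{with the same orientation}, and of the double cover
of $(E,h)$ corresponding to $\gamma^2$. The class $\phi$ pulls back to $P$.

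Apply Remark \ref{flat} to $P$, and then Proposition \ref{hyperbolize} to the
resulting complex, with its three cone points as $\mathcal V$. Here we first fix
$t_1\geq\rho_0+30$ with $e^{30-t_1}\leq\delta$, and take $\rho_1=t_1+30$. We obtain
a space $Z$ of volume $O(R^{m-1})$.

Around each of the three cone points put $t=\rho-\log2$. On the region
$|t-t_1|\leq25$, the metric of $Z$ is $(1+O(\delta))$-bi-Lipschitz to
$dt^2+e^{2t}h$, on $E$ or on its double cover. Remove the three sets $\{t<t_1\}$.
Glue in two copies of the tube $T$ of Lemma \ref{tube}, and one copy of its double
cover. By Lemma \ref{tube}(3) and Proposition \ref{hyperbolize}(3), all points
within distance $10$ of the complement $A$ of the open tubes are
$O(\delta)$-hyperbolic.

Lemma \ref{smooth} now gives a closed oriented $\epsilon$-pinched manifold. Let
$M$ be a component of it which contains a copy of $T$. Then
$\vol(M)\asymp R^{m-1}$, which is assertion (1) of the theorem. The class
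$\pi^*\phi$ extends over the tubes, since each tube has the same fundamental group
as its boundary. We denote the extension again by $\phi\in H^1(M;\BZ)$.

Loops of length at most $1$ based within distance $10$ of $A$ are contractible.
Hence the geodesic loops of length at most $1$ in $M$ are exactly those of the
hyperbolic tubes, and the metric is unchanged in their $2$-neighborhoods.

\subsection{Computing the eta invariant}

For $|\omega|=1$, let $L_\omega$ be the flat line bundle with holonomy
$\omega^\phi$, and write $D_\omega=D_{L_\omega}$. Let $\sigma$ be the reduction
of $\phi$ modulo $2$, so that $L_\omega\otimes\sigma=L_{-\omega}$. Take $\omega=1$
if $m$ is odd, and $\omega=i$ if $m$ is even. By Lemma \ref{BL}, assertion (2)
follows from the next proposition, with $L=L_\omega$.

\begin{prop}\label{eta}
For large $R$ we have $|\eta(L_\omega)-\eta(L_{-\omega})|\geq cR^m$.
\end{prop}

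\begin{proof}
Fix a smooth even function $\beta:\BR\to[0,1]$, supported in $[-1,1]$ and equal to
$1$ near $0$. Split $a_t(\lambda)=\lambda e^{-t^2\lambda^2}$ as $a_t'+a_t''$, where
$\widehat{a_t'}=\beta\,\hat a_t$. Recall that $\hat a_t(u)$ is a constant multiple
of $ut^{-3}e^{-u^2/4t^2}$.

\medskip

{\bf The error term.} The functions $a_t''$, $t\leq1$, are bounded in the Schwartz
space, and so are the functions $t^3a_t'$, $t\geq1$. Also
$\int_1^\infty|a_t(\lambda)|\,dt\leq Ce^{-\lambda^2}$. Therefore
$$
 \int_0^\infty|a_t''(\lambda)|\,dt\leq C(1+|\lambda|)^{-2n}.
$$
Convolve the right-hand side with a non-negative Schwartz function whose Fourier
transform is supported in $[-1,1]$. This gives a function
$p(\lambda)\asymp(1+|\lambda|)^{-2n}$ with $\hat p$ supported in $[-1,1]$.

On the universal cover of $M$, the kernel of $p(D)$ is supported within distance
$1$ of the diagonal, by finite propagation speed. It is uniformly bounded, by
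elliptic regularity and the curvature bounds in Lemma \ref{smooth}. So
\eqref{count} gives
\begin{align*}
 \int_0^\infty|\Tr a_t''(D_{\pm\omega})|\,dt
 &\leq C\Tr p(D_{\pm\omega})\\
 &\leq C\int_M\#\{g\in\pi_1(M):d(\tilde x,g\tilde x)\leq1\}\,dx
 \leq CR^{m-1}.
\end{align*}

{\bf The main term.} The kernel of $a_t'(D)$ is smooth, and is also supported
within distance $1$ of the diagonal. Hence $\Tr a_t'(D_{\pm\omega})$ is the sum of
an identity term and of terms coming from the geodesic loops of length at most
$1$. Each loop is weighted by its holonomy, and the kernel along it is that of
$\BH^n$.

In the difference between $\omega$ and $-\omega$, the identity term cancels, and so
do all loops on which $\phi$ is even. In particular the doubly covered tube
contributes nothing. What remains are the odd powers of $\gamma$ in the one or two
copies of $T$, and these copies are equally oriented. By Lemma \ref{tube}(3), each
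copy contributes the whole integral \eqref{orb}. Since
$\int_0^\infty\hat a_t(u)\,dt$ is a non-zero constant multiple of $1/u$, we obtain
$$
 \eta(L_\omega)-\eta(L_{-\omega})
 =\kappa\sum_{k\ \mathrm{odd}}\omega^k\beta(k\ell)\,\tau_k+O(R^{m-1}),
$$
where $|\kappa|$ is bounded from below in terms of $n$.

We have $\tau_{-k}=(-1)^{m+1}\tau_k$. By the choice of $\omega$, the number
$\omega^k+(-1)^{m+1}\omega^{-k}$ has absolute value $2$ for every odd $k$. So, by
Lemma \ref{angles}, the sum has absolute value at least
$$
 2\Big(\tau_1-\sum_{k=3}^{1/\ell}|\tau_k|\Big)\geq R^m .
$$
This dominates the error term.
\end{proof}

The proofs of Theorems \ref{hyp} and \ref{main} are complete.

\section{Some remarks on constant curvature}

\begin{rem}
The manifolds of Theorem \ref{hyp} contain a closed geodesic of length
$\ell\asymp\vol(M)^{-(n+1)/(n-3)}$. The pigeonhole argument of
\cite[section 13.3]{Gel} bounds the systole of a closed hyperbolic manifold of odd
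dimension from below by this same power of the volume. Our examples show that the
exponent is attained by almost hyperbolic manifolds whose tubes are exactly
hyperbolic.
\end{rem}

\begin{rem}
The curvature differs from $-1$ only because of the way in which the tubes are
closed up. To obtain hyperbolic manifolds with $\Delta(M)/\vol(M)$ unbounded by
this method, one would need many copies of $T$ in one closed hyperbolic manifold.
They would have to fill a proportion of the volume much larger than $1/R$, and
their contributions to the eta invariant must not be cancelled. We do not know how
to construct such manifolds. In the other direction, Theorem \ref{main} shows that
a linear triangulation theorem for hyperbolic manifolds of odd dimension would have
to use the exact value of the curvature outside the Margulis tubes.
\end{rem}

\end{document}
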